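\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\def\DEF#1{\textbf{\emph{#1}}}

\begin{document}
\title{Computing Klee's measure and Shapley values for boxes\\ below the $n^{d/2}$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Klee's measure problem asks for the volume of the union of $n$ axis-parallel boxes in $\RR^d$. The exponent $d/2$ obtained by Overmars and Yap in 1988 has not been improved in any dimension. We give, for every fixed $d\ge 3$, a deterministic algorithm that takes $O(n^{d/2-\delta_d})$ time, where $\delta_d>0$.

The same bound holds for the expected volume of the union of stochastic boxes and of the bounding box of stochastic points. For the corresponding coalitional games, we obtain all the Shapley values with relative error $\eps$ in $O(n^{d/2-\delta_d}\log^2(1/\eps))$ time.

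The algorithm adds up many small subproblems, each with its variables permuted differently, evaluates them all at once, and subtracts the unwanted terms. We show that a bounded number of such steps turns every unwanted term into one that rectangular matrix multiplication handles quickly.
\end{abstract}

\section{Introduction}

Given a family of axis-parallel boxes, we can ask how much volume they cover and how much of it should be credited to each box. The first question is Klee's measure problem~\cite{Klee}. Game theory has a standard answer to the second. A \DEF{coalitional game} consists of a set $P$ of $n$ players and a function $v\colon 2^P\to\RR$ with $v(\emptyset)=0$. The \DEF{Shapley value} $\phi(p,v)$ is the expectation of $v(S\cup\{p\})-v(S)$, where $S$ is the set of players that precede $p$ in a uniformly random order. Taking for $S$ a uniformly random subset of $P\setminus\{p\}$ gives the \DEF{Banzhaf value}.

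Cabello and Chan~\cite{CC} studied Shapley values for areas in the plane, including unions of anchored rectangles and bounding boxes. They pointed to the connection with stochastic point sets and asked whether substantial improvements are possible in higher dimensions. There we meet an old obstacle. Shapley values add up to $v(P)$, so computing them for a union of boxes includes solving Klee's measure problem, whose exponent has been $d/2$ since the work of Overmars and Yap~\cite{OY}. The objective of this paper is to lower that exponent.

\paragraph{Coalitional games for boxes.}
All boxes are axis-parallel. We consider the following games in $\RR^d$.
\begin{description}
\item[{\sc VolumeUnion} game:] The players are boxes and $v(S)$ is the volume of their union. Boxes anchored at the origin are a special case.
\item[{\sc VolumeBoundingBox} game:] The players are points and $v(S)$ is the volume of the bounding box of $S$.
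\item[{\sc VolumeAnchoredBoundingBox} game:] The same, with the origin added to $S$.
\end{description}
All three lead to one integral. Given a box $\Delta$ and $n$ boxes $B$ with real weights $\lambda_B$, their \DEF{weighted measure} is
\[
 K(\lambda)~=~\int_\Delta\ \prod_{B\ni x}\lambda_B\ dx .
\]
When all weights are $0$, this is the volume of the uncovered part of $\Delta$.

\paragraph{Overview of the results.}
We compute the weighted measure, and thus Klee's measure, exactly in $O(n^{d/2-\delta_d})$ time for every $d\ge3$ (Theorem~\ref{thm:main}). In particular, the volume of a union of boxes in $\RR^3$ takes $O(n^{3/2-\delta})$ time. The consequences for the three games are in Theorem~\ref{thm:shapley}. The constants $\delta_d$ are very small and we do not estimate them.

Here is the idea for $d=3$. Cut each axis into about $\sqrt n$ slabs. The answer is then essentially a sum $\sum_z f_1(z)f_2(z)f_3(z)$ over the $n^{3/2}$ grid cells, where $f_i(z)$ is a length measured along axis $i$. Regard $z$ as a string of bits. Each $f_i$ is redundant at every scale: if we vary the last $\ell$ bits of the other two slab numbers, the resulting $4^\ell$ values are linear combinations of only about $2^\ell$ numbers. We call such an array a \emph{tower}.

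We first show that the linear maps arising here can be applied at almost no cost beyond reading their input and writing their output. The reason is that their coefficients are assembled from two-dimensional data, which many cells share. Next we show that one may exchange bits in one factor relative to another, although one does not control in which factor this succeeds. The goal is to make the product of two factors redundant, because the sum is then a small bilinear form. Aligning two towers just fails to achieve this, as $2^\ell\cdot2^\ell=4^\ell$. However, the tie allows a change of basis after which the third tower can be aligned too. A second change of basis, followed by sorting along one axis, gives the gain.

\paragraph{Related work.}
In the plane, Klee's measure takes $O(n\log n)$ time. For $d\ge3$, the $O(n^{d/2}\log n)$ bound of~\cite{OY} was reduced by Chan~\cite{Chan10,Chan13} to $O(n^{d/2})$, the best bound so far. Smaller exponents are known for special shapes, such as cubes and orthants~\cite{Bringmann,Chan13}. Sampling approximates the volume in $O(n/\eps^2)$ time~\cite{KLM}.

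A reduction from clique detection suggests that $d/2$ is optimal for combinatorial algorithms~\cite{Chan10}. K\"unnemann~\cite{Kun} proved that $3/2$ is optimal in $\RR^3$ for all algorithms under the hyperclique hypothesis; see~\cite{GK} for $d\ge4$. That hypothesis was recently refuted by Alman et al.~\cite{ALPPW}, Chan et al.~\cite{CIMY} and Fischer~\cite{Fischer}. This removed the lower bound, but gave no algorithm for boxes, since the reduction goes in the other direction. Indeed, each factor of a hyperclique sum ignores some of the variables, whereas a tower depends on all of them.

Several ingredients below have earlier sources. Adding up independent products and subtracting corrections is Pan's aggregation technique~\cite{Pan}; Solomonik and Demmel~\cite{SD} use it with permuted indices. Exchanging indices so that two factors merge is central to~\cite{ALPPW,Fischer}, and Lemma~\ref{le:chain} is an unbalanced, matrix-valued relative of their results. The cutting and simplification of boxes follow~\cite{OY,Chan13}, the buckets of Section~\ref{sec:build} follow Matou\v sek~\cite{Mat}, and the decomposition of a game into one game per location follows~\cite{CC}.

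\paragraph{Assumptions.}
The dimension $d\ge3$ is a constant. As in~\cite{CC}, the model is the real RAM with unit-cost operations. The notation $\tO$ hides polylogarithmic factors.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:linear}--\ref{sec:towers} are algebraic and treat linear maps, exchanges of variables, and towers. Section~\ref{sec:boxes} reduces the weighted measure to towers. Section~\ref{sec:shapley} returns to the games, and Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and $\mathbf 1[\cdot]$ for an indicator. For an assignment $z$ to Boolean variables, $z_X$ is its restriction to a set $X$ of variables. A function \DEF{ignores} $X$ if it does not depend on the variables in $X$.

\subsection{Weighted boxes.}
We use a discrete form of the weighted measure. An \DEF{instance} of size $n$ has an open box $\Delta$, at most $n$ weighted boxes, and on each axis $i$ a set of $O(n)$ points, called \DEF{masses}, with weights $\omega_i(\cdot)$. No mass has the coordinate of a facet. The value of the instance is
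\[
 \sum_{x}\ \prod_{i=1}^d\omega_i(x_i)\prod_{B\ni x}\lambda_B ,
\]
where $x$ ranges over the points of $\Delta$ whose coordinates are all masses. To obtain $K(\lambda)$, put a mass between any two consecutive facet coordinates, weighted by their distance.

To \DEF{restrict} an instance to an open box $\Gamma$, we do the following~\cite{Chan13}. Discard the boxes and masses outside $\Gamma$. A box that constrains at most one coordinate inside $\Gamma$ is removed, and its weight is multiplied into the masses it covers on that axis. Finally, merge consecutive masses that no remaining facet separates, adding their weights. With a segment tree this takes near-linear time and no divisions. The new value is the contribution of $\Gamma$ to the old one. The new size is linear in the number of $(d-2)$-faces that meet $\Gamma$, plus one. When we plan to cut later along prescribed grid lines, we do not merge across them.

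For a set $J$ of at least two axes, a \DEF{$J$-face} is a face of a box obtained by fixing exactly the coordinates in $J$. To \DEF{$r$-cut} a cell along axis $j$, we cut it, for each $J\ni j$, at the $r$-quantiles of the $j$th coordinates of the $J$-faces that meet it, and restrict to each part. There are $O(r)$ open parts. For each $J\ni j$, each part meets at most a $1/r$ fraction of those $J$-faces.

\subsection{Algebraic tools.}
We use three known facts.
\begin{itemize}
\item For each $\eta>0$ there is an integer $k$ such that a $p\times p$ matrix can be multiplied by a $p\times p^k$ matrix with $O(p^{k+1+\eta})$ arithmetic operations (Lotti and Romani~\cite{LR}).
\item If a polynomial is computed by a straight-line program, then all its first partial derivatives can be computed with a constant factor more operations (Baur and Strassen~\cite{BS}).
\item There are $2^{\lfloor b/20\rfloor}$ words in $\{0,1\}^b$ with pairwise Hamming distance at least $b/3$. Choosing them greedily takes $O(4^b)$ time, and succeeds because a ball of radius $b/3$ has at most $2^{0.92b}$ words. We call them \DEF{codewords}.
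\end{itemize}

\section{Linear maps with shared coefficients}\label{sec:linear}

Rectangular matrix multiplication applies one matrix to many vectors in almost linear time per vector. We extend this to a product of matrices, each of which is shared by a different family of vectors. The inner dimensions of the product hardly affect the running time.

\begin{lemma}\label{le:chain}
For each integer $r\ge1$ and all $\alpha,\eta\in(0,1]$ there is $\gamma>0$ with the following property. Let $q\le2^{\gamma m}$. For $z\in\{0,1\}^m$, let $A_1(z),\dots,A_r(z)$ be matrices with at most $q$ rows and columns whose product is $p\times p$. Suppose that each $A_i$ ignores a given set of at least $\alpha m$ variables and is given as a table over the other variables. Given vectors $x(z)\in\RR^p$, we can compute $A_1(z)\cdots A_r(z)\,x(z)$ for all $z$ in $2^m p\,q^{\eta}m^{O(1)}$ time.
\end{lemma}
\begin{proof}
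We use induction on $r$. For $r=1$, each matrix is applied to at least $2^{\alpha m}$ vectors. This exceeds $p^k$ when $\gamma$ is small, so we can use~\cite{LR}.

Let $r\ge2$, and let $M$ be the largest power of two with $M\le q^{\eta/2r}$. If $M=1$, then $q=O(1)$ and the claim is trivial. Otherwise $M\ge q^{\eta/4r}$. If $Mp>q$, we pad the matrices to size $q\times q$ and apply them one at a time, using the case $r=1$. This costs $q^{1+\eta/2}\le pq^\eta$ per vector.

Suppose that $Mp\le q$. Write $z=(\mu,y)$, where $\mu$ consists of $\log_2M$ variables. Among the variables of $y$ choose $3r$ disjoint sets $K_i,L_i,R_i$ of size $b=\lfloor\alpha m/6r\rfloor$, such that $A_i$ ignores $K_i\cup L_i\cup R_i$. Give each $\mu$ its own codeword of length $b$. Let $\sigma_\mu$ exchange the $k$th variable of $R_i$ with the $k$th variable of $L_{i+1}$, for all $i<r$ and all positions $k$ where the codeword has a $1$. Put $A_i^\mu(y)=A_i(\mu,\sigma_\mu y)$ and $x^\mu(y)=x(\mu,\sigma_\mu y)$. We want the vectors $A_1^\mu\cdots A_r^\mu x^\mu$.

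Form $\bar A_1$ by stacking the matrices $A_1^\mu$ vertically, and $\bar A_r$ by placing the matrices $A_r^\mu$ side by side. For $1<i<r$ let $\bar A_i=\sum_\mu A_i^\mu$. Stack the vectors $x^\mu$ into $\bar x$. Since $\bar A_i$ ignores $K_i$, we can compute $\bar A_1\cdots\bar A_r\bar x$ recursively, with $Mp$ in place of $p$ and $2^m/M$ in place of $2^m$. Block $\mu_1$ of the result is
\[
 \sum_{\mu_2,\dots,\mu_r}A_1^{\mu_1}A_2^{\mu_2}\cdots A_r^{\mu_r}x^{\mu_r}.
\]
We compute and subtract each term in which $\mu_i\ne\mu_{i+1}$ for some $i$. At each position where these two codewords differ, $A_i^{\mu_i}$ and $A_{i+1}^{\mu_{i+1}}$ ignore the same variable of the corresponding pair. Their product therefore ignores $b/3$ variables, and we tabulate it as one matrix. By the case $r-1$, with $\eta/2$, the at most $M^r$ unwanted terms take $M^r2^mp\,q^{\eta/2}m^{O(1)}\le2^mp\,q^\eta m^{O(1)}$ time. Building the new tables takes $2^{m-b/3}q^{O(1)}m^{O(1)}$ time, which is negligible for small $\gamma$.

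The recursive call preserves $q$, $M$ and the product $2^mp$, and the recursion has depth at most $4r/\eta$. At each level $\alpha$ decreases by a constant factor. Hence one constant $\gamma$ serves all levels.
\end{proof}

We package this as a model of computation. Let $t$ be a large integer and $N$ a power of two. A \DEF{value} is a real function of an index $I=(I_1,\dots,I_d)\in[N]^d$. A function of $I$ is \DEF{local} if it depends on at most two of $I_1,\dots,I_d$. It is \DEF{simple} if it is given as a sum of $2^{O(t)}$ products of local functions. Sums of $2^{O(t)}$ simple functions and products of $O(1)$ simple functions are simple. So is the indicator of any condition on $O(1)$ local functions that have $2^{O(t)}$ possible outcomes each, as we see by summing over the outcomes. A \DEF{simple combination} is a linear combination of values with simple coefficients.

A \DEF{program} starts from input values, given as tables, and has $O(1)$ steps. Each step creates any number of new values, each of which is a simple combination of values from earlier steps or a product of two of them. The \DEF{size} of the program is the total number of values, including the inputs. The number of terms in a combination is not counted.

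\begin{lemma}\label{le:run}
Fix $\eta>0$ and the constants hidden in the preceding definitions. If $t/\log N$ is at most a sufficiently small constant, then a program of size $W=2^{O(t)}$ can be executed in $\tO(N^dW2^{\eta t})$ time.
\end{lemma}
\begin{proof}
Products are computed directly. The combinations in one step amount to applying a $W\times W$ matrix with simple entries. List all terms of all entries; there are $q=2^{O(t)}$ of them. The matrix is the product of a constant matrix that copies the appropriate value to each term, one diagonal matrix depending on $(I_i,I_j)$ for each pair $i<j$, and a constant matrix that adds the terms of each row. As $d\ge3$, each of these ignores at least a $1/d$ fraction of the bits of $I$. Apply Lemma~\ref{le:chain} with an exponent $\eta'$ such that $q^{\eta'}\le2^{\eta t}$.
\end{proof}

All programs below are explicit. Their coefficients are obtained from the given local tables in $2^{O(t)}N^2$ time, which is negligible. Whenever we assume that something is a simple combination, we assume that its coefficients are given.

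\section{Exchanging variables}\label{sec:swap}

\subsection{Factors and types}
Let $V$ be a set of $O(t)$ Boolean variables. A \DEF{factor} is an array of values $f(z)$, $z\in\{0,1\}^V$, together with a \DEF{seed}: a list of $2^{|V|-\Omega(t)}$ values of which each $f(z)$ is a simple combination. Simple combinations of the seed are called \DEF{derived} values.

The factor has \DEF{dimension at most $D$ on} $X\subseteq V$ if there are derived values $g(y,\xi)$, for $y\in\{0,1\}^{V\setminus X}$ and $0\le\xi<D$, and simple coefficients $c(z,\xi)$, such that
\begin{equation}\label{eq:dim}
 f(z)~=~\sum_\xi c(z,\xi)\,g(z_{V\setminus X},\xi).
\end{equation}
For example, a factor that ignores $X$ has dimension at most $1$ on $X$. We use two rules.
\begin{itemize}
\item[(D1)] Dimension at most $D$ on $X$ implies dimension at most $2^{|X'\setminus X|}D$ on any set $X'$. Just make the variables of $X'\setminus X$ part of the index $\xi$.
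\item[(D2)] If $O(1)$ factors have dimensions at most $D_1,D_2,\dots$ on the same set $X$, and $\prod_iD_i\le2^{|X|-\Omega(t)}$, then their entrywise product is a factor. Its seed consists of the old seeds and the products $\prod_ig_i(y,\xi_i)$, and is computed by a program of size $2^{|V|-\Omega(t)}$.
\end{itemize}

The \DEF{sum} of a tuple of $O(1)$ factors is $\langle f_1,\dots,f_k\rangle=\sum_z\prod_if_i(z)$. A \DEF{type} fixes $V$ and places requirements on each factor separately, such as a bound on its seed or on its dimension on a specified set. Thus, if we take each factor from a different tuple of a type, we get a tuple of that type again.

A type has \DEF{cost} $C$ if there is a constant $c$ such that, whenever $2^{ct}\le L\le2^{O(t)}$, the total of the sums of any $L$ tuples of the type is computed from their seeds by a program of size $O(LC)$. Every type has cost $2^{|V|}$. It is \DEF{easy} if it has cost $2^{|V|-\delta t}$ for a constant $\delta>0$. Types come in families, indexed by $t$ and by choices of sets of variables, and the constants must be the same throughout a family. In all our arguments, $\delta$ and $c$ depend neither on the number of terms in the simple coefficients nor on the number of variables that the requirements do not mention.

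A type with two factors is easy. Indeed, the sum is a bilinear form in the two seeds with simple coefficients; we apply its matrix to one seed, multiply entrywise by the other, and add. Consequently, a type is easy whenever (D2) merges its factors into two.

\subsection{The exchange argument}
For a set $S$ of disjoint pairs of variables, let $f^S$ be the factor $f$ with the two variables of each pair exchanged. In the next lemma we prescribe a set $\Pi_i$ of exchanges for each factor other than the first. For at least one factor, almost all of them are carried out.

\begin{lemma}\label{le:swap}
Consider a type of tuples $(f_1,\dots,f_k)$, a constant $\tau>0$, and a set $\Pi=\Pi_2\sqcup\dots\sqcup\Pi_k$ of disjoint pairs of variables. Call a sequence $S_2,\dots,S_k\subseteq\Pi$ \emph{final} if
\begin{itemize}
\item[\textup{(a)}] each $S_i$ is empty or contains at least a third of $\Pi_i$, and
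\item[\textup{(b)}] $|\Pi_i\setminus S_i|\le\tau t$ for some $i$.
\end{itemize}
If the types $(f_1,f_2^{S_2},\dots,f_k^{S_k})$ given by the final sequences are easy, then the original type is easy.
\end{lemma}
\begin{proof}
Consider a sequence that satisfies (a) but not (b), and put $S_1=\emptyset$. Let $M=2^{\lfloor\eps t\rfloor}$, where $0<\eps\le\tau/20$ is chosen below. Using codewords on each set $\Pi_i\setminus S_i$, choose $T_1,\dots,T_M\subseteq\bigcup_i(\Pi_i\setminus S_i)$ such that, for $\mu\ne\nu$, the symmetric difference $T_\mu\oplus T_\nu$ contains at least a third of every $\Pi_i\setminus S_i$.

Divide the $L$ given tuples into batches of $M$, and evaluate the fewer than $M$ leftover tuples directly. Denote the tuples of a batch by $(f_{1,\mu}^{S_1},\dots,f_{k,\mu}^{S_k})$, $\mu\in[M]$. We have
\[
 \Bigl\langle\sum_\mu f_{1,\mu}^{S_1\oplus T_\mu},\dots,\sum_\mu f_{k,\mu}^{S_k\oplus T_\mu}\Bigr\rangle
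 ~=~\sum_{\mu_1,\dots,\mu_k}\bigl\langle f_{1,\mu_1}^{S'_1},\dots,f_{k,\mu_k}^{S'_k}\bigr\rangle,
 \qquad S'_i=S_i\oplus T_{\mu_i}\oplus T_{\mu_1},
\]
because applying $T_{\mu_1}$ to all factors does not change a sum. The entries of the $k$ arrays on the left are simple combinations of the seeds. So the left side needs only $O(2^{|V|})$ new values for the whole batch. The terms with $\mu_1=\dots=\mu_k$ give the total we want, and we subtract the others.

Consider any other term. We have $S'_1=\emptyset$. If $\mu_i=\mu_1$, then $S'_i=S_i$. If $\mu_i\ne\mu_1$, then $S'_i$ contains $S_i\cap\Pi_i$ and at least a third of $\Pi_i\setminus S_i$. Hence the new sequence satisfies (a), no set $\Pi_i\setminus S_i$ grows, and at least one loses a third of its size. As $|\Pi|=O(t)$, we reach a final sequence after $O(1)$ such steps.

By induction on the maximum number of remaining steps, the new types have cost $2^{|V|-\delta t}$ for some $\delta>0$. For each fixed $(\mu_1,\dots,\mu_k)$ we treat the terms from all batches together; there are enough of them if $c$ is large. Apart from the seeds, the cost per tuple is
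\[
 O\bigl(2^{|V|}/M+M^{k-1}2^{|V|-\delta t}\bigr).
\]
Choosing $\eps\le\delta/k$ completes the induction. The lemma is the case where all $S_i$ are empty.
\end{proof}

With three factors, two of which ignore some variables, we do control which factor moves.

\begin{lemma}\label{le:move}
Let $A_1,A_2$ be disjoint sets of variables of the same size $\Omega(t)$. Let $X,X'$ be sets of equal size that avoid $A_1\cup A_2$, and let $\tau>0$ be a constant. Consider a type $(u,v,w)$ in which $u$ ignores $A_2$, $v$ ignores $A_1$, and $w$ has dimension at most $D$ on $X$. The type is easy if it becomes easy when we keep all requirements on $u$, on $v$ and on the seeds, and ask instead that $w$ have dimension at most $2^{\tau t}D$ on $X'$.
\end{lemma}
\begin{proof}
We may assume $\tau t<|A_1|$. Apply Lemma~\ref{le:swap}, where $\Pi_2$ matches $A_1$ with $A_2$, and $\Pi_3$ matches $X\setminus X'$ with $X'\setminus X$. Take a final sequence. If $S_2\ne\emptyset$, then $u$ and $v^{S_2}$ both ignore the same third of $A_2$, and (D2) merges them. If $S_2=\emptyset$, then (b) holds for $i=3$. The image of $X$ under $S_3$ then contains all but $\tau t$ variables of $X'$, and we apply (D1) to $w^{S_3}$.
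\end{proof}

We refer to this reduction as \DEF{moving} $w$ from $X$ to $X'$. The following change of basis creates factors that ignore variables.

\begin{lemma}\label{le:flat}
Let $X=\Xi_1\sqcup\dots\sqcup\Xi_{d-1}$, where $|\Xi_i|=\ell$. Suppose that each $f_i$, $i<d$, has dimension at most $2^{\ell+s}$ on $X$, with values $g_i$ in~\eqref{eq:dim}. Then $\langle f_1,\dots,f_d\rangle$ is the total of $2^{(d-1)s}$ sums $\langle u_1,\dots,u_{d-1},w\rangle$ of factors with the same seeds. In each of them,
\[
 u_i(z)=g_i\bigl(z_{V\setminus X},\,2^\ell e_i+z_{\Xi_i}\bigr)
\]
for a fixed integer $e_i$, where $z_{\Xi_i}$ is read as a binary number, and $w(z)$ is a simple combination of the values $f_d(z')$ such that $z'$ agrees with $z$ outside $X$.
\end{lemma}
\begin{proof}
For $0\le e_1,\dots,e_{d-1}<2^s$, take $w(z)=\sum_{z'}f_d(z')\prod_{i<d}c_i(z',2^\ell e_i+z_{\Xi_i})$. Substitute~\eqref{eq:dim} for $f_1,\dots,f_{d-1}$ and change the order of summation.
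\end{proof}

\section{Towers}\label{sec:towers}

\subsection{Notation for towers}
From now on $V$ contains variables $a_{j,\ell}$, for each \DEF{axis} $j\in[d]$ and \DEF{level} $\ell\in[t]$, and possibly others. A \DEF{profile} is a map $\beta\colon[t]\to[d]$. For $0\le\ell\le t$ define the set of $(d-1)\ell$ variables
\[
 X_\beta(\ell)=\{a_{j,\ell'}\mid \ell'\le\ell,\ j\ne\beta(\ell')\}.
\]
We write $X(\ell)$ when $\beta$ is constantly $1$.

A \DEF{tower} of height $t$, profile $\beta$ and slack $s$ is a factor $f$, with a seed of size at most $2^{|V|-t/2}$, equipped with derived values
\[
 g_\ell(y,\xi),\qquad 0\le\ell\le t,\quad y\in\{0,1\}^{V\setminus X_\beta(\ell)},\quad 0\le\xi<2^{\ell+s}.
\]
Those in which $y$ is a restriction of $z$ are the \DEF{$\ell$-entries at $z$}. We require that $f(z)$ be a simple combination of the $0$-entries at $z$, and that for all $\ell<\ell'$ each $\ell$-entry at $z$ be a simple combination of the $\ell'$-entries at $z$. Exchanging two variables of the same level changes only the profile of a tower. A tower is also a tower of any smaller height $\Omega(t)$.

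For $d=3$ we need one more property, which reflects that the entries will be weights of intervals on a line. A tower with constant profile $1$ is \DEF{ordered} if the following holds for every positive integer $\rho\le t/13$, with $\ell=9\rho$ and $h=4\rho$. There are two arrays $g^2,g^3$ of derived values, indexed like $g_\ell$, such that each $\ell$-entry at $z$ is a simple combination of the entries of $g^2$ and $g^3$ at $z$. Moreover, for each $j\in\{2,3\}$, the entries of $g^j$ and of $g_{\ell+h}$ have \DEF{labels}, which are integers of magnitude $2^{O(t)}$ depending on $I$, such that:
\begin{itemize}
\item[(O1)] Each entry of $g^j$ at $z$ is a simple combination of the $(\ell+h)$-entries at $z$ in which, for every $I$, only entries with the same label have nonzero coefficients.
\item[(O2)] The label of $g^j(y,\xi)$ depends on $I$ only through $(I_1,I_j)$, and ignores the variables of the remaining axis $5-j$. The indicator that a given $(\ell+h)$-entry has a given label is simple.
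\item[(O3)] Increasing $\xi$ by one increases the label of $g^j(y,\xi)$ by $0$ or $1$.
\item[(O4)] When only $\xi$ and $a_{j,\ell+1},\dots,a_{j,\ell+h}$ vary, no label occurs on more than $2^{h+1}$ entries of $g^j$.
\end{itemize}

Let $\T_k(t,s)$ be the family of types that consist of $d$ towers of height $t$, with specified profiles and specified slacks at most $s$, such that
\begin{itemize}
\item the first tower has constant profile $1$, and is ordered if $d=3$;
\item each of the first $k$ profiles differs from $1$ on at most $s$ levels.
\end{itemize}
Boxes will give us $\T_1$. We prove that $\T_k$ is easy by going down from $k=d-1$, and we begin with the step that is specific to three dimensions.

\subsection{The last step in three dimensions}

\begin{lemma}\label{le:three}
Let $d=3$, $\rho=\lfloor t/17\rfloor$, $\ell=9\rho$, and $X=X(\ell)=\Xi_1\sqcup\Xi_2$ with $|\Xi_1|=|\Xi_2|=\ell$. The following type $(u,v,w)$, with seeds of size at most $2^{|V|-t/2}$, is easy:
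\begin{itemize}
\item $u(z)=g^j(z_{V\setminus X},2^\ell e+z_{\Xi_1})$ for some $e$, where $g^j$ belongs to an ordered tower of slack at most $\rho/4$;
\item $v$ ignores $\Xi_1$;
\item $w$ has dimension at most $2^{\ell+\rho/4}$ on $X$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h=4\rho$. Let $A_1$ be the $\rho$ least significant variables of $\Xi_1$, and let $A_2$ be any $\rho$ variables of $\Xi_2$. Let $E$ and $C$ be the variables of levels $\ell+1,\dots,\ell+h$ on the axes $j$ and $5-j$, respectively. Let $C'$ be the next $h$ variables of axis $5-j$. Put $Z=E\cup(\Xi_1\setminus A_1)$, so that
\[
 X(\ell+h)=A_1\sqcup Z\sqcup\Xi_2\sqcup C .
\]
In this proof $y$ denotes an assignment to the variables outside $X(\ell+h)$.

First, move $w$ from $X\setminus(A_1\cup A_2)$ to $X'=(\Xi_2\setminus A_2)\cup C\cup C'$. Both sets have $16\rho$ variables. We choose $\tau$ so that the dimension grows by a factor of at most $2^{\rho/8}$.

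Next we sort. Given $y$ and $z_C$, an assignment to $Z$ selects a \emph{run} of $2^\rho$ consecutive entries of $g^j$, indexed by $A_1$. Sort the assignments to $Z$ by the first label of their run, breaking ties lexicographically. Let $\pi_y(r)$ be the assignment of rank $r$. By (O2), the permutation $\pi_y$ depends on $I$ only through $(I_1,I_j)$, and it ignores $C\cup C'$. By construction it ignores $A_1\cup\Xi_2$. In all three factors substitute $\pi_y(z_Z)$ for $z_Z$. For each $I$ this only reorders the terms of the sum. Since the indicators $\mathbf 1[\pi_y(r)=r']$ are local, the new arrays are factors with the same seeds. Moreover, $u$ still ignores $\Xi_2$ and $v$ still ignores $A_1$. Since $\pi_y$ neither reads nor changes a variable of $X'$, the dimension bound for $w$ on $X'$ is preserved.

Now $z_Z$ is a rank. Let $Z_0$ be its $h$ least significant variables, and move $w$ from $X'$ to $X''=(\Xi_2\setminus A_2)\cup C\cup Z_0$. The factor $u$ is unchanged, and $w$ has dimension at most $2^{\ell+\rho/2}$ on $X''$. An assignment $q$ to $Z\setminus Z_0$ selects a \emph{group} of $2^h$ runs that are consecutive in the sorted order. By~\eqref{eq:dim}, $w(z)$ is a simple combination of derived values $\hat g(y,z_{A_1\cup A_2},q,\xi)$, where $q$ is the group of $z$ and $\xi<2^{\ell+\rho/2}$.

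It remains to show that $uw$ is a factor. Fix $y$ and an $(\ell+h)$-entry $G=g_{\ell+h}(y,\xi')$, and let $\kappa$ be its label for some $I$. By (O1) and (O3), $G$ contributes to $u(z)$ only if the run of $z$ has its first label in $(\kappa-2^\rho,\kappa]$. By (O4) there are at most $2^{\rho+h+1}$ such runs, and they are consecutive. They therefore lie in the groups $q_G+i$, $0\le i\le2^{\rho+1}$, where $q_G$ is determined by $y$, $\kappa$ and $(I_1,I_j)$. Summing over $\kappa$ and using (O2), we see that each indicator $\mathbf 1[q_G+i=q]$ is simple. So a program can form the products
\[
 G\cdot\sum_q\mathbf 1[q_G+i=q]\ \hat g(y,z_{A_1\cup A_2},q,\xi)
\]
for all $y$, $G$, $z_{A_1\cup A_2}$, $i$ and $\xi$. Each $u(z)w(z)$ is a simple combination of them: expand both factors and use the same indicators to select $i$. The number of products is
\[
 O\bigl(2^{|V|-2\ell-2h}\cdot2^{\ell+h+\rho/4}\cdot2^{2\rho}\cdot2^{\rho}\cdot2^{\ell+\rho/2}\bigr)=O\bigl(2^{|V|-\rho/4}\bigr).
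\]
They form a seed for $uw$, and only two factors remain.
\end{proof}

\subsection{Aligning the towers}

\begin{lemma}\label{le:base}
There is $\eps>0$ such that $\T_{d-1}(t,\eps t)$ is easy.
\end{lemma}
\begin{proof}
Let $\ell=t$ if $d\ge4$, and $\ell=9\lfloor t/17\rfloor$ if $d=3$. Let $\ell_0=\lfloor\theta t\rfloor$ and $s=\lfloor\eps t\rfloor$. We will choose first $\theta>0$ and then $\eps\le\theta$. Let $R$ be the set of all variables of the levels $1,\dots,\ell_0$, and let $\beta_i$ be the profile of the tower $f_i$.

By (D1), each $f_i$ with $i<d$ has dimension at most $2^{\ell_0+2s}$ on $X(\ell_0)$. Lemma~\ref{le:flat} replaces the tuple by $2^{2(d-1)s}$ tuples $(u_1,\dots,u_{d-1},w)$. We claim that these have cost $2^{|V|-\delta t}$, with $\delta>0$ independent of $\eps$. The lemma then follows by taking $\eps\le\delta/4d$.

Each nonzero $u_i(z)$ is an $\ell_0$-entry of $f_i$ at a point that agrees with $z$ outside $R$. Likewise, $w(z)$ is a simple combination of values of $f_d$ at such points. Express these through the $\ell$-entries, and note that $|R\setminus X_{\beta_i}(\ell)|=\ell_0$. This shows that the $i$th factor has dimension at most $2^{\ell+s+\ell_0}$ on $X_{\beta_i}(\ell)\cup R$. By (D1), each $u_i$ has dimension at most $2^{\ell+3\ell_0}$ on $X(\ell)$, and $w$ has dimension at most $2^{\ell+2\ell_0}$ on $X_{\beta_d}(\ell)\setminus R$.

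In the notation of Lemma~\ref{le:flat}, $u_1$ ignores $\Xi_2\subseteq R$. The product $u_2\cdots u_{d-1}$ ignores $\Xi_1\subseteq R$ and is a factor by (D2). Hence we can move $w$ from $X_{\beta_d}(\ell)\setminus R$ to $X(\ell)\setminus R$, losing a factor of at most $2^{\ell_0}$ in its dimension. By (D1), we may now assume that all $d$ factors have dimension at most $2^{\ell+(d+2)\ell_0}$ on the same set $X(\ell)$.

If $d\ge4$, then both $2\ell$ and $(d-2)\ell$ are at most $|X(\ell)|-\ell$. For small $\theta$, rule (D2) merges the first two factors, and also the last $d-2$. This proves the claim.

If $d=3$, then $u_1(z)$ is zero or an $\ell_0$-entry at $z$ of an ordered tower. So $u_1$ is the sum of two factors, whose values at $z$ are simple combinations of the entries at $z$ of $g^2$ and of $g^3$, respectively. For each of the two, apply Lemma~\ref{le:flat} on $X(\ell)$, using $g^j$ in~\eqref{eq:dim}. This preserves the dimension bound for $w$ on $X(\ell)$. We obtain $2^{O(\ell_0)}$ tuples. For small $\theta$, the nonzero ones are as in Lemma~\ref{le:three} and have cost $2^{|V|-\delta_0t}$, where $\delta_0>0$ is an absolute constant. Taking $\theta$ small compared to $\delta_0$ proves the claim.
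\end{proof}

\begin{theorem}\label{thm:towers}
There is $\eps>0$, depending only on $d$, such that $\T_1(t,\eps t)$ is easy.
\end{theorem}
\begin{proof}
By Lemma~\ref{le:base}, it suffices to show the following for $1\le k\le d-2$ and $\eps\le1$: if $\T_{k+1}(t,\eps t)$ is easy, then so is $\T_k(t,\tau t)$, where $\tau=(\eps/3)^d$.

Each of the first $k$ towers has dimension at most $2^{t+2\tau t}$ on $X(t)$, and $|X(t)|\ge(k+1)t$. By (D2) their product is a factor. We apply Lemma~\ref{le:swap} to this factor and $f_{k+1},\dots,f_d$. To keep the pairs disjoint, we give each tower its own range of levels. Put $t_i=\lfloor(\eps/3)^{i-k-1}t\rfloor$ and, for $k<i\le d$,
\[
 \Pi_i=\bigl\{\{a_{1,\ell},\,a_{\beta_i(\ell),\ell}\}\ \big|\ t_{i+1}<\ell\le t_i,\ \beta_i(\ell)\ne1\bigr\}.
\]
In a final type the first $k$ towers are unchanged and the others are still towers. For some $i>k$, the new profile of $f_i$ differs from $1$ on at most $t_{i+1}+\tau t\le\eps t_i$ of the levels $1,\dots,t_i$. Regard all towers as having height $t_i=\Omega(t)$, and put $f_i$ in position $k+1$. We get a type in $\T_{k+1}(t_i,\eps t_i)$, which is easy.
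\end{proof}

\section{Union of boxes}\label{sec:boxes}

\subsection{Reducing to rectangles}
An instance is \DEF{pairwise} if each box constrains only two coordinates $x_i,x_j$. We regard such a box as a \DEF{rectangle} in the plane $(i,j)$. The following kind of reduction also appears in~\cite{Chan13}.

\begin{lemma}\label{le:pairwise}
In $\tO(n^{d/2-1/9})$ time, an instance of size $n$ can be split into $O(n^{d/3})$ pairwise instances of size $O(n^{1/3})$.
\end{lemma}
\begin{proof}
Let $r$ be the smallest integer with $r^{36}>8n$. Perform $12$ rounds, in each of which we $r$-cut all cells along each axis in turn. After round $i$ there are $O(r^{id})$ cells, and each meets at most a fraction $r^{-i|J|}$ of the $J$-faces. In the end, a cell meets no $J$-face with $|J|=3$, and $O(n^{1/3})$ with $|J|=2$. Round $i$ takes $\tO(r^{id}\,n/r^{2(i-1)})$ time. The total is $\tO(n^{d/3+7/18})$, which is within the bound for $d\ge3$.
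\end{proof}

Consider now a pairwise instance of size $n$. Since the masses avoid the sides of the rectangles, we may perturb the sides so that they lie inside $\Delta$ and have distinct coordinates. Let $Q=2^m$ satisfy $\sqrt n\le Q<2\sqrt n$. Divide each axis into $Q$ intervals, called \DEF{slabs}, each with $O(Q)$ masses and side coordinates, none of them on its boundary. Number the slabs with $m$-bit integers. A \DEF{grid cell} $a=(a_1,\dots,a_d)$ is a product of $d$ slabs, and a \DEF{block} of the plane $(i,j)$ is a product of two slabs.

\subsection{Handling few blocks}
The corners may be distributed very unevenly among the blocks. The next lemma lets us set aside the crowded ones.

\begin{lemma}\label{le:sparse}
Let $\zeta\in(0,1)$ be a constant, and suppose that $O(n^{1-\zeta})$ blocks are marked. The total contribution of the grid cells that project to some marked block can be computed in $n^{d/2-\Omega(\zeta)}$ time.
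\end{lemma}
\begin{proof}
We treat one plane at a time, and afterwards cover each of its marked blocks with a rectangle of weight $0$, so that nothing is counted twice. Each slab still has $O(Q)$ sides. Consider the plane $(1,2)$. Let $r=n^{\Theta(\zeta)}$ be a power of two, with a small constant in the exponent. Let $k_H$ be the number of corners in the marked block $H$.

We first restrict the instance to $H\times\RR^{d-2}$ for each marked $H$. For $d\ge4$ we do this directly, in $\tO(n^{2-\zeta})$ total time. For $d=3$ we recursively quarter the plane along grid lines, down to squares of $r\times r$ blocks. A square of $u\times u$ blocks has an instance of size $O(uQ)$, because each remaining rectangle has a side in one of its $2u$ slabs. So the recursion takes $\tO(Q^3/r)$ time, after which each marked block takes $\tO(rQ)$ time.

The instance for $H$ has $k_H$ faces with $J=\{1,2\}$. It has $O(Q)$ faces for each pair $J$ that contains exactly one of $1,2$, and $O(Q^2)$ for each other pair. We $r$-cut along the axes $3,\dots,d$ for $b$ rounds, where $b=O(1)$ is maximal with $r^b\le Q/r$. Round $i$ produces $O(r^{i(d-2)})$ cells, each from an instance of size $O\bigl(k_H+(Q/r^{i-1})^{\min(2,d-2)}\bigr)$. This takes $\tO(k_H(Q/r)^{d-2}+r^2Q^{d-2})$ time.

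In each of the $O((Q/r)^{d-2})$ final cells, only $O(r^4)$ rectangles lie in planes other than $(1,2)$. Their sides divide the cell into a grid of $r^{O(1)}$ boxes. The contribution of such a box is the product of a constant, $d-2$ sums of masses, and the value of the planar instance in one cell of the induced grid in the plane $(1,2)$. To find all these planar values, we halve and restrict recursively, first along the lines of this grid and then at the median corner, until no corners remain. Each corner goes to at most one side, so this takes $\tO(k_H+r^{O(1)})$ time.

Since $\sum_Hk_H=O(n)$, the total time is $\tO(n^{d/2}/r+n^{d/2-\zeta}r^{O(1)})$.
\end{proof}

\subsection{Weights of intervals}
Let $U_\ell(a_j)$ be the union of the $2^\ell$ slabs whose numbers agree with $a_j$ outside the $\ell$ least significant bits. For $i\ne j$, the product $a_i\times U_\ell(a_j)$ is a \DEF{strip} of level $\ell$. Let $L^{ij}_\ell(a)$ be the list of the corners in this strip, sorted by $x_i$, with ties broken in a fixed way. The corners in the lists $L_\ell^{ij}(a)$, $j\ne i$, divide the slab $a_i$ into \DEF{$\ell$-intervals}. One of them starts at the left end of the slab and one starts at each corner; ties give empty intervals.

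Consider the rectangles of the plane $(i,j)$ whose $x_i$-range has an endpoint in the slab $a_i$. Let $F^{ij}_\ell(a,x)$ be the product of the weights of those that contain $\{x\}\times U_\ell(a_j)$. For an interval $J\subseteq a_i$ define
\[
 \varphi^i_\ell(a,J)~=~\sum_{x\in J}\omega_i(x)\prod_{j\ne i}F^{ij}_\ell(a,x).
\]
Neither this function nor the $\ell$-intervals depend on the last $\ell$ bits of any $a_j$, $j\ne i$.

For $\ell<\ell'$ we have $F^{ij}_\ell=F^{ij}_{\ell'}F^{ij}_{\ell,\ell'}$, where the last factor comes from the rectangles whose $x_j$-range contains $U_\ell(a_j)$ but not $U_{\ell'}(a_j)$. The $x_j$-range of such a rectangle has an endpoint in $U_{\ell'}(a_j)$. Hence each endpoint of its $x_i$-range inside $a_i$ is the coordinate of a corner in $L^{ij}_{\ell'}(a)$. It follows that $F^{ij}_{\ell,\ell'}(a,x)$ depends on $x$ only through the rank of $x$ in that list. If $J$ is a union of $\ell'$-intervals $J'$, we therefore have
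\begin{equation}\label{eq:link}
 \varphi^i_\ell(a,J)~=~\sum_{J'}\varphi^i_{\ell'}(a,J')\prod_{j\ne i}F^{ij}_{\ell,\ell'}(a,J').
\end{equation}

On the block $a_i\times a_j$, the rectangles with an endpoint in exactly one of the two slabs are accounted for by $F_0^{ij}$ and $F_0^{ji}$. Any other rectangle that meets the block either covers it or has a corner in it. The product $G^{ij}$ of the weights of those that contain $(x_i,x_j)$ depends only on the block and on the ranks of $x_i$ in $L_0^{ij}(a)$ and of $x_j$ in $L_0^{ji}(a)$. So the contribution of the grid cell $a$ is
\begin{equation}\label{eq:cell}
 \sum_{J_1,\dots,J_d}\ \prod_{i<j}G^{ij}(a,J_i,J_j)\ \prod_{i=1}^d\varphi^i_0(a,J_i),
\end{equation}
where $J_i$ ranges over the $0$-intervals of $a_i$.

\begin{lemma}\label{le:top}
For $0\le t\le m$, all numbers $\varphi^i_t(a,J)$, where $J$ is a $t$-interval, can be computed in $\tO(Q^d/2^t)$ time.
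\end{lemma}
\begin{proof}
Level $m$ takes $\tO(n)$ time with segment trees. We then descend one level at a time using~\eqref{eq:link}. Each sequence of $(\ell+1)$-intervals gives rise to $2^{d-1}$ sequences of $\ell$-intervals, whose weights take near-linear time, again with segment trees. At level $\ell$ there are $dQ(Q/2^\ell)^{d-1}$ sequences, and each corner appears in $2(Q/2^\ell)^{d-2}$ of them. Their total length is $O(Q^d/2^\ell)$.
\end{proof}

\subsection{From rectangles to towers}\label{sec:build}

\begin{lemma}\label{le:main}
The value of a pairwise instance of size $n$ can be computed in $n^{d/2-\Omega(1)}$ time.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:towers}, there are $\eps_0\in(0,1/2]$ and $\delta>0$ such that $\T_1(t,\eps_0t)$ has cost $2^{|V|-\delta t}$. Let $c$ be an integer that serves as the constant in the definition of cost. Let $t=\lfloor\gamma m\rfloor$, where the constant $\gamma>0$ is chosen last, and let $s=\lfloor t\min(\eps_0/2,\delta/4d)\rfloor$. We start by applying Lemma~\ref{le:top}.

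Write $a_j=(I_j,b_j,z_j)$, where $z_j$ consists of the last $t$ bits and $b_j$ of the preceding $ct$ bits. Thus $I_j$ takes $N=Q/2^{(c+1)t}$ values. The variable $a_{j,\ell}$ is the $\ell$th least significant bit of $a_j$, and $V$ consists of these $dt$ variables. The grid cells with the same $(I,b)$ form a \DEF{cluster}.

\emph{Heavy strips.} A strip of level $\ell\le t$ is \DEF{heavy} if it has more than $2^{\ell+s}$ corners. The heavy strips contain $O(tn/2^s)=n^{1-\Omega(1)}$ blocks. We mark them and apply Lemma~\ref{le:sparse}. What remains are the grid cells none of whose strips is heavy.

\emph{Buckets.} For fixed $b$ and $z$, each list $L^{ij}_\ell(a)$ is a local function of $I$. The way in which different lists interleave is not, so we discretize it. Divide the sorted sequence of all $O(Q)$ corners over each slab into $2^{Ct}$ \DEF{buckets} of $O(Q/2^{Ct})$ consecutive corners, where $C$ is a constant. A cluster is \DEF{bad} if, for some $a$ in it and some $i$, corners from two different lists $L_t^{ij}(a)$ and $L_t^{ij'}(a)$ share a bucket. There are $O(Q^3/2^{Ct})$ pairs of corners that share a bucket, and each makes at most $Q^{d-3}$ clusters bad. So we can list the $O(Q^d/2^{Ct})$ bad clusters. The remaining grid cells of one cluster can be evaluated by~\eqref{eq:link} and~\eqref{eq:cell} in $2^{O(t)}$ time, with a constant independent of $C$. For large $C$, all bad clusters thus take $\tO(Q^d/2^t)$ time.

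In a strip of level $t$ that is not heavy, give each corner of $L_t^{ij}(a)$ a \DEF{key}, consisting of its bucket, the axis $j$, and its position in the list. Order keys lexicographically, and give the left end of the slab a key smaller than all others. There are $2^{O(t)}$ possible keys. Unless the cluster is bad, the order of the keys is the true order of the corners. For each possible key $\kappa$, the numbers of corners in $L^{ij}_\ell(a)$ with key less than $\kappa$, and at most $\kappa$, are local functions with $2^{O(t)}$ outcomes. We call them the \emph{counters} of $\kappa$.

\emph{The towers.} Fix $b$ and an axis $i$. Define the $\ell$-entry with index $\xi$ at $z$ as $\varphi^i_\ell(a,J)$, where $J$ is the $\xi$th $\ell$-interval, counted from $0$. We set the entry to $0$ instead if there is no such interval, if the cluster is bad, or if some strip $a_i\times U_{\ell'}(a_j)$ with $j\ne i$ and $\ell\le\ell'\le t$ is heavy. The entries have the form required for constant profile $i$ and slack $s+d$. The $t$-entries are known. There are at most $2^{|V|-t/2}$ of them, and they form the seed.

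For $\ell<\ell'$, equation~\eqref{eq:link} expresses the $\ell$-entry $\xi$ through the $\ell'$-entries $\xi'$. The coefficient is the indicator that none of the above strips is heavy, which is a product of local functions, times
\[
 \sum_\kappa\mathbf 1[\text{$\kappa$ starts the $\xi'$th $\ell'$-interval}]\cdot\mathbf 1[\text{$\kappa$ is in the $\xi$th $\ell$-interval}]\cdot\prod_{j\ne i}F^{ij}_{\ell,\ell'}(a,\kappa).
\]
Here we use the order of the keys, and $F^{ij}_{\ell,\ell'}(a,\kappa)$ is the value at the rank just after $\kappa$. It is a local function; for a rank that only occurs on empty intervals it may be defined arbitrarily. Both indicators are conditions on $O(1)$ counters of $\kappa$. Hence the coefficient is simple. In a bad cluster the resulting identities also hold, as all entries are zero.

In the same way, summing over the keys that start $J_1,\dots,J_d$ shows that $\prod_{i<j}G^{ij}$ is simple for fixed indices $\xi_1,\dots,\xi_d$ of the $0$-intervals. (The weights of the covering rectangles are multiplied for all blocks in advance, in $\tO(n)$ time, with a two-level segment tree.) Let $f_i(z)$ be the $0$-entry $\xi_i$ of axis $i$, and multiply $f_d(z)$ by $\prod_{i<j}G^{ij}$. These are towers. By~\eqref{eq:cell}, the contribution still missing is the total of $\langle f_1,\dots,f_d\rangle$ over all $b$, all $\xi_1,\dots,\xi_d$, and all $I$.

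\emph{For $d=3$, the first tower is ordered.} Fix $\ell$ and $h$ with $\ell+h\le t$. For $j\in\{2,3\}$, call the corners in positions $1,2^h+1,2\cdot2^h+1,\dots$ of $L^{1j}_{\ell+h}(a)$ the \emph{$j$-separators}. Cut the $\ell$-intervals at all separators of both kinds, and call the parts \emph{pieces}. For $\xi\ge1$, the entry $\xi$ of $g^j$ is $\varphi^1_\ell(a,J)$, where $J$ is the $\xi$th piece that starts at a corner of the plane $(1,j)$. The entry $0$ of $g^2$ is the weight of the piece that starts at the left end of the slab, and the entry $0$ of $g^3$ is zero. We set entries to zero in the same cases as for the $\ell$-entries. At most $2^{\ell+s+1}+1$ indices are needed, and each $\ell$-entry is the sum of the weights of its pieces.

For a given $j$, label a piece or an $(\ell+h)$-interval by the number of $j$-separators at or before its start, in the order of the keys. The index $0$ of $g^j$ gets label $0$, and each unused index gets the label of its predecessor plus one. If a strip $a_1\times U_{\ell'}(a_j)$ with $\ell\le\ell'\le t$ is heavy, we treat all positive indices as unused. An $(\ell+h)$-entry with no interval, or one that was set to zero because of a heavy strip, gets label $0$.

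Each piece is a union of $(\ell+h)$-intervals with the same label, so~\eqref{eq:link} gives (O1). The coefficients, and the indicators of the labels, are simple by the previous argument, using additional counters for the separators. The starts of the pieces in $g^j$ are the corners of $L^{1j}_\ell(a)$ and the $j$-separators, and these depend only on $a_1$ and $a_j$. This gives (O2). Every $j$-separator starts such a piece, which gives (O3). Finally, let $a_{j,\ell+1},\dots,a_{j,\ell+h}$ vary. At most $2^h$ corners of $L^{1j}_{\ell+h}(a)$ have a given label, and each belongs to $L_\ell^{1j}(a)$ for exactly one assignment. Each of the $2^h$ assignments adds at most one further entry with that label. This gives (O4).

\emph{Running time.} We have $L=2^{cdt+d(s+d)}$ tuples of one type in $\T_1(t,\eps_0t)$. A program of size $O(L2^{dt-\delta t})$ computes the total of their sums. For small $\gamma$, Lemma~\ref{le:run} with $\eta=\delta/4$ executes it in time
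\[
 \tO\bigl(N^dL\,2^{dt-3\delta t/4}\bigr)=\tO\bigl(Q^d2^{ds-3\delta t/4}\bigr)=\tO\bigl(Q^d2^{-\delta t/2}\bigr).
\]
We add its outputs over all $I$. Since $t=\Omega(\log n)$, every part takes $n^{d/2-\Omega(1)}$ time.
\end{proof}

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is $\delta_d>0$ such that the weighted measure of $n$ boxes in $\RR^d$, and its partial derivatives with respect to all the weights, can be computed deterministically in $O(n^{d/2-\delta_d})$ time. In particular, Klee's measure problem can be solved in $O(n^{d/2-\delta_d})$ time.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{le:main} to each instance from Lemma~\ref{le:pairwise}. This takes $n^{d/3}(n^{1/3})^{d/2-\Omega(1)}=n^{d/2-\Omega(1)}$ time. The algorithm never branches on a weight and never divides by one. For fixed boxes it is therefore a straight-line program for the polynomial $K(\lambda)$, and~\cite{BS} gives the derivatives.
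\end{proof}

\section{Shapley values}\label{sec:shapley}

Suppose that each player $p$ is absent independently with probability $\lambda_p\in(0,1]$, and let $E(\lambda)$ be the expectation of $v$ on the set of players that are present.

\begin{theorem}\label{thm:shapley}
For every $d\ge3$ there is $\delta_d>0$ such that the following holds for the {\sc VolumeUnion}, {\sc VolumeBoundingBox} and {\sc VolumeAnchoredBoundingBox} games with $n$ players. The expectation $E(\lambda)$ and all the Banzhaf values can be computed exactly in $O(n^{d/2-\delta_d})$ time. For $0<\eps\le1/2$, all the Shapley values can be computed deterministically, each with relative error at most $\eps$, in $O(n^{d/2-\delta_d}\log^2(1/\eps))$ time.
\end{theorem}
\begin{proof}
Let $\Delta$ contain the input and the origin. Write $v(S)=\int_\Delta v_x(S)\,dx$, where $v_x(S)$ indicates that the shape defined by $S$ contains $x$. For the union, $E(\lambda)=\vol(\Delta)-K(\lambda)$.

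The bounding box of $S$ contains $x$ exactly when $S$ meets each of the $2d$ closed axis-parallel halfspaces with $x$ on their boundary. Let $T$ range over the sets of directions of such halfspaces, and let $P_T(x)$ be the set of players in their union. By inclusion-exclusion,
\[
 v_x(S)=\sum_T(-1)^{|T|}\,\mathbf 1[S\cap P_T(x)=\emptyset].
\]
The set $B_{p,T}=\{x\in\Delta\mid p\notin P_T(x)\}$ is a box, possibly empty. So the integrated expectation of the indicator is $\prod_p\lambda_p$ times the weighted measure of the boxes $B_{p,T}$ with weights $1/\lambda_p$. In the anchored game we also replace $\Delta$ by the corresponding box of the origin. In all three games, Theorem~\ref{thm:main} gives $E$ and its gradient.

Let $m_p(\mu)$ be $-\partial E/\partial\lambda_p$ at $\lambda=(\mu,\dots,\mu)$. This is the expected marginal contribution of $p$ when each other player is absent with probability $\mu$. The Banzhaf value is $m_p(1/2)$. Generating the random order from independent uniform arrival times gives Owen's formula~\cite{Owen}, $\phi(p,v)=\int_0^1m_p(\mu)\,d\mu$.

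To evaluate the integral, cut $[0,1]$ at the points $1-2^{-i}$, $1\le i\le\lceil\log_2n\rceil$. Divide each interval into $q$ equal parts, interpolate at their $q$ right endpoints, and integrate the interpolating polynomial. The absolute values of the Lagrange basis polynomials add up to at most $q2^q$ on the interval. For $0\le k<n$, we have $|\mu^k|\le e$ on the complex disk with the same center as the interval and three times its radius. So the Taylor polynomial of $\mu^k$ of degree $q-1$ has error $O(3^{-q})$ on the interval. Hence the rule integrates each such monomial with error $O(q(2/3)^q)$. This is at most $\eps4^{-d}n^{-2d}$ for some $q=O(\log(n/\eps))$.

Now fix $x$ and $p$. In the game $v_x$, the function $m_p$ is a signed sum of at most $4^d$ such monomials. If $p$ never changes $v_x$, this function is identically zero and the rule makes no error. Otherwise $p$ belongs to a minimal set $S$ with $v_x(S)=1$, and $|S|\le2d$. A random order starts with $S\setminus\{p\}$, followed by $p$, with probability at least $n^{-2d}$. In both cases the error is at most $\eps\,\phi(p,v_x)$, and integrating over $x$ gives the claimed accuracy. We use $O(q\log n)$ gradient evaluations and $O(q^2)$ time for the weights of the rule. Decreasing $\delta_d$ absorbs the factors $\log n$.
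\end{proof}

\section{Conclusions}\label{sec:concl}

The exponent of Klee's measure problem is smaller than $d/2$ in every dimension $d\ge3$, and the improvement carries over to expected volumes and to Shapley values of high precision. The saving shrinks with each nested use of Lemma~\ref{le:swap}, so the algorithm is far from practical. What is the true exponent in $\RR^3$? Can the saving be made proportional to $d$?

Our Shapley values are approximate, although their cost is only polynomial in the number of correct digits. Exact integration needs $n$ nodes, and we do not know whether exact values can be found in $o(n^{d/2})$ time. Finally, the method relies on subtraction. It would be interesting to extend it to optimization problems with the same barrier, such as finding a point of maximum depth in a set of boxes.

\end{document}
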